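# Polynomial mixing of the low-temperature Ising model with plus boundary conditions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $d\ge2$ and all sufficiently low temperatures, Glauber dynamics for the Ising model in a cube of side $L$ with plus boundary conditions mixes in time at most $L^{C}$, where $C$ depends only on $d$. For $d\ge 3$, not even a quasi-polynomial bound was known. It follows that the Poincaré and log-Sobolev constants grow at most polynomially in the coexistence regime, and that the plus phase relaxes at least at a stretched-exponential rate. With a theorem of Gheissari and Sly, it also gives rapid phase ordering from biased random initial states in every dimension. The proof compares the cube with a helically twisted torus, on which the global spin flip is a power of a unit translation.

## 1. Introduction

For finite $U\subset\mathbb Z^d$, let $\mu_U^\pm$ be the Ising measure with weight $\exp(\beta\sum_{u\sim v}\sigma_u\sigma_v)$ and all spins outside $U$ equal to $\pm1$. In the heat-bath Glauber dynamics, each spin in $U$ is resampled at rate one from its conditional law. The mixing time $t_{\rm mix}$ is the first time at which the total variation distance from equilibrium is at most $1/4$ for every initial state. Write $\Lambda_L=\{1,\dots,L\}^d$.

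For a class of unbounded spin systems, Royer [19] showed that a uniform log-Sobolev inequality for a *single* boundary condition forces uniqueness of the Gibbs measure. Zitt [24] showed that the constant may even grow like $cL/\log L$. He then used a toy model of Bodineau and Martinelli [2] to discuss how far such criteria can be weakened.

The underlying question is how large these constants really are in a pure phase, when phases coexist. For the low-temperature Ising model with plus boundary, the log-Sobolev constant is at least $L^{2-o(1)}$ [2]. Lifshitz's law [14] predicts a mixing time of order $L^2$. Proving any polynomial upper bound has been a long-standing problem.

**Previous results.**

- For $d=2$, the successive bounds were $\exp(L^{1/2+o(1)})$ by Martinelli [16], $\exp(L^{o(1)})$ by Martinelli and Toninelli [17], and $L^{O(\log L)}$ by Lubetzky, Martinelli, Sly and Toninelli [15]. Very recently Ganguly and Gheissari [8] proved $t_{\rm mix}\le L^{C(\beta)}$ for all $\beta>\beta_c$, using the random-walk structure of planar interfaces.
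- For $d\ge3$ at fixed positive temperature, the best bound I know of has the form $\exp(L^{d-2+o(1)})$ and goes back to Sugimine [22]. Gheissari and Sly [9] state a quasi-polynomial bound, uniform in large $\beta$, as an assumption, and verify it for $d=2$.
- At zero temperature the bound $L^{2+o(1)}$ is known in all dimensions [5, 3, 13].

**Theorem 1.** *For every $d\ge2$ there are $\beta_0$ and $C$, depending only on $d$, such that for all $\beta\ge\beta_0$, $L\ge2$ and $\Lambda\subset\Lambda_L$, the Glauber dynamics for $\mu_\Lambda^+$ satisfies*
$$t_{\rm mix}\le L^{C}.$$

In the following corollaries, $d\ge2$, $\beta\ge\beta_0(d)$, and $c,C>0$ depend only on $d$.

**Corollary 2.** *The measure $\mu^+_{\Lambda_L}$ has Poincaré constant at most $L^C$ and log-Sobolev constant at most $\beta L^C$.*

With [2], this shows that the log-Sobolev constant at coexistence lies between two powers of $L$. In particular, in no dimension $d\ge2$ does polynomial growth of this constant imply uniqueness for the Ising model.

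**Corollary 3.** *Let $P_t$ be the Glauber semigroup on $\mathbb Z^d$ and $\mu^+$ the plus phase. If $|f|\le1$ and $f$ depends on $m$ spins, then*
$$|P_tf(+)-\mu^+(f)|+\operatorname{Var}_{\mu^+}(P_tf)\le Cm\,e^{-t^{c}}.$$

For $d=2$, stretched-exponential decay of the autocorrelation is due to [8].

**Corollary 4.** *There is $p_0(d)<1$ with the following property. Start the dynamics on $(\mathbb Z/N\mathbb Z)^d$ from independent spins, each equal to $+1$ with probability $p>p_0$. With probability $1-o(1)$ over the initial state, its law at all times $t\in[N^{o(1)},e^{\Omega(N^{d-1})}]$ is within total variation distance $N^{-10}$ of the Gibbs measure conditioned on nonnegative magnetization.*

Indeed, [9, Theorem 3] proves this statement, and its analogue on $\mathbb Z^d$, assuming $t_{\rm mix}\le C\exp((\log L)^C)$ for cubes with plus boundary, uniformly in large $\beta$. Theorem 1 verifies that assumption in every dimension.

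We do not obtain the Lifshitz exponent $2$, and we do not reach $\beta_c$. We also do not decide whether the Poincaré constant stays bounded for $d\ge3$, as the heuristics in [11, 2, 24] suggest.

**Idea of the proof.** By monotonicity, the dynamics with plus boundary dominates the restriction to $\Lambda$ of the dynamics on any larger graph. That graph need not be ferromagnetic away from $\Lambda$. So we look for a larger system whose *stationary* dynamics carries $\Lambda$ from the minus phase to the plus phase in polynomial time.

An antiperiodic torus contains an interface, but for $d\ge3$ the interface is rigid. We therefore twist the torus so that the interface carries a step, the step carries a step, and so on down to a single line. Moving this line advances the interface like a screw. Formally, a unit translation $S$ of the twisted torus of side $n$ satisfies $S^{n^{d-1}}\sigma=-\sigma$.

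We realize $S$ by single spin flips, shifting one slab of logarithmic width at a time. The main estimate, Proposition 10, says that the resulting shear has only polynomial cost. The same estimate bounds the free energy of each twist. This lets us prove it by induction on the number of twists.

**Credit for tools.** Exchanging two samples on their disagreement set goes back to van den Berg [1]; see also Sheffield [20]. Lemma 5 is the canonical path method of Jerrum and Sinclair [12], in a form close to that of Galanis and Štefankovič [7]. Reflection positivity is from [6], and was applied to interfaces by Shlosman and Vignaud [21]. The use of weak Poincaré inequalities [18] along a sequence of warm starts, in Lemma 14, follows [10, 8]. Screw-periodic boundary conditions are a familiar device in numerical studies of steps.

## 2. Preliminaries

Throughout, $C$ denotes a constant that depends only on $d$ and may change from line to line. We take $\beta\ge\beta_0(d)$ large and set
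$$\varepsilon=2e^{-2\beta},\qquad \kappa=\frac{\beta}{4d}.$$
Let $n\ge e^\beta$ be a power of $2$, so that $n$ is large too. Let $\ell$ be the smallest power of $2$ with $\kappa\ell\ge2d\log n$. Then
$$n^{2d}\le e^{\kappa\ell}\le n^{4d},\qquad 32\ell\le n.\tag{1}$$
In particular, every factor $e^{C\beta\ell}$ is at most a power of $n$ depending only on $d$.

An edge $uv$ is *broken* if $\sigma_u\sigma_v=-1$. Under $\mu_U^\pm$, and under the ferromagnetic measure with free boundary conditions, every edge set $A$ satisfies
$$\mathbb P(A\text{ is broken})\le\varepsilon^{|A|}.\tag{2}$$
Indeed, in the Edwards–Sokal coupling a broken edge is closed, and each edge is closed with conditional probability at most $\varepsilon$ given the other edges.

A set of edges is *linked* if it is connected under the relation of lying on a common plaquette (unit square). At most $C^m$ linked sets of size $m$ contain a given edge. A linked set contains linked subsets of all smaller sizes. If $\mathbb Z^d$ or a box is partitioned into two connected sets, then the edges between them form a linked set [23].

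### Exchanging two samples

Let $\nu$ be an Ising measure on a graph with at most $n^d$ vertices and degrees at most $2d$. Its weight is
$$w(\sigma)=\exp\Big(\sum J_{uv}\sigma_u\sigma_v+\sum h_v\sigma_v\Big),\qquad |J_{uv}|\le\beta.$$
For configurations $X,Y$, let $D=\{v:X_v\ne Y_v\}$. Exchanging $X$ and $Y$ on a set $Q\subset D$ gives a pair $(X^Q,Y^Q)$ with the same disagreement set. Only edges between $Q$ and $D\setminus Q$ change the product of the weights. If there are $e(Q)$ such edges, then
$$w(X)w(Y)\le e^{4\beta e(Q)}\,w(X^Q)w(Y^Q).\tag{3}$$

Let $\nabla_vf$ be the change in $f$ when the spin at $v$ is flipped, and put $\|\nabla f\|_\nu=\sum_v\nu|\nabla_vf|$. In all our dynamics the flip rates are at least $e^{-4d\beta}/2$. If $|f|\le1$, the spectral theorem bounds the Dirichlet form of $P_tf$ by $1/(4t)$. By Cauchy–Schwarz,
$$\|\nabla P_tf\|_\nu\le e^{2d\beta}(n^d/t)^{1/2}\le n^{3d}t^{-1/2}.\tag{4}$$

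Suppose the vertices are divided into layers indexed by integers, with edges only within a layer or between consecutive layers. Call a set *$m$-thin* if each of its connected components has at most $m$ vertices in each layer.

**Lemma 5.** *Let $X,Y$ be independent with law $\nu$, and let $|f|\le1$. Then*
$$\nu|f-\nu f|\le e^{8d\beta m}\|\nabla f\|_\nu+2\,\mathbb P(D\text{ is not }m\text{-thin}).$$

*Proof.* Order each $m$-thin set $D_0$ as $v_1,v_2,\dots$, component by component, and layer by layer within each component. Every initial segment $Q_i=\{v_1,\dots,v_i\}$ has $e(Q_i)\le2dm$. On the event $D=D_0$,
$$|f(X)-f(Y)|\le\sum_i|\nabla_{v_i}f(X^{Q_{i-1}})|.$$
Exchange on $Q_{i-1}$ is a bijection of this event. So (3) gives
$$\mathbb E\big[|\nabla_{v_i}f(X^{Q_{i-1}})|;\,D=D_0\big]\le e^{8d\beta m}\,\mathbb E\big[|\nabla_{v_i}f(X)|;\,D=D_0\big].$$
Sum over $i$ and $D_0$, and use $\nu|f-\nu f|\le\mathbb E|f(X)-f(Y)|$. ∎

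**Lemma 6.** *Let $U\subset\mathbb Z^d$ with $|U|\le n$, and let $P_t^{U,\pm}$ be the semigroup for $\mu_U^\pm$. For $|f|\le1$ and $t\ge n^C$,*
$$\mu_U^\pm\big|P_t^{U,\pm}f-\mu_U^\pm f\big|\le n^{-10d}.$$

*Proof.* Use the layers $\{x_1=i\}$ and $m=2\ell$. Suppose a component of $D$ has more than $m$ sites in one layer. Its outer edge boundary is linked. It has more than $m$ edges, because it meets the line in direction $1$ through each of those sites. Each of its edges is broken in $X$ or in $Y$.

By (2) and (1), this has probability at most $2dn(C\varepsilon)^{2\ell}\le 2dn\,e^{-2\beta\ell}\le n^{-11d}$. Apply Lemma 5 to $P_t^{U,\pm}f$ and use (4). ∎

## 3. Twisted tori

For $\sigma:\mathbb Z^d\to\{\pm1\}$ define
$$(S_j\sigma)(x)=\sigma(x+e_{j+1})\quad(1\le j<d),\qquad S_d\sigma=-\sigma.$$
For $0\le k\le d$, let $\Omega_k$ be the set of $\sigma$ such that, for all $x$,
$$\sigma(x+ne_j)=\begin{cases}\sigma(x),&j\le k,\\ (S_j\sigma)(x),&j>k.\end{cases}\tag{5}$$
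Thus $\Omega_d$ describes the ordinary torus, and $\Omega_{d-1}$ the torus that is antiperiodic in the last direction. The model we ultimately need is $\Omega_1$.

Let $G_k$ be the quotient of the graph $\mathbb Z^d$ by the lattice whose $j$-th basis vector is $ne_j-e_{j+1}$ if $k<j<d$, and $ne_j$ otherwise. This basis is triangular. Hence $\{0,\dots,n-1\}^d$ is a fundamental domain, and the values of $\sigma\in\Omega_k$ on it are arbitrary. Every nonzero lattice vector has a coordinate of absolute value at least $n$. So a box with fewer than $n$ sites per side embeds in $G_k$ as an induced subgraph.

For $\sigma\in\Omega_k$, the product $\sigma_u\sigma_v$ along an edge of $\mathbb Z^d$ depends only on the image of that edge in $G_k$. Broken edges of $G_k$ are therefore well defined, as is the disagreement set of two configurations. Put
$$\mu_k(\sigma)=Z_k^{-1}\exp\Big(\beta\sum_{uv\in E(G_k)}\sigma_u\sigma_v\Big).$$
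On the fundamental domain this is an Ising measure with couplings $\pm\beta$. It is invariant under all translations and under $\sigma\mapsto-\sigma$.

Fix $k\ge1$, and call the sets $\{x_k=i\}$ *slices*. A slice configuration obeys the relations (5) with $j\ne k$. These relations are the same for $\Omega_k$ and $\Omega_{k-1}$. The transfer matrix between consecutive slices is
$$T=W^{1/2}\Big(\bigotimes_v\begin{pmatrix}e^\beta&e^{-\beta}\\e^{-\beta}&e^\beta\end{pmatrix}\Big)W^{1/2},$$
where the diagonal matrix $W$ holds the weight of the edges inside a slice. The matrix $T$ is symmetric and positive semidefinite, and $T(S_kx,S_ky)=T(x,y)$. We have
$$Z_k=\sum_xT^n(x,x),\qquad Z_{k-1}=\sum_xT^n(S_kx,x)\le Z_k,\tag{6}$$
where the inequality is Cauchy–Schwarz for $T^n$.

**Lemma 7.** *Let $1\le k\le d-1$.*

*(a) If $A$ is a set of edges in one direction $j\le k$, then $\mu_k(A\text{ is broken})\le\varepsilon^{|A|}$.*

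*(b) Let $s\le n$ be a power of $2$. If $A$ is a set of edges in direction $k+1$, contained in $s$ consecutive slices $\{x_k=i\}$, then*
$$\mu_k(A\text{ is broken})\le (Z_{k+1}/Z_k)^{s/n}\,\varepsilon^{|A|}.$$

*Proof.* (a) By symmetry, take $j=k$. Let $A_i$ be the part of $A$ between slices $i-1$ and $i$. Define $T_i$ from $T$ by replacing the tensor factor of each edge of $A_i$ by the $2\times2$ matrix with all entries $e^{-\beta}$. The total weight of the event is at most $\operatorname{Tr}(T_1\cdots T_n)$.

The new factor has eigenvalues $2e^{-\beta}$ and $0$. The old one has eigenvalues $2\cosh\beta$ and $2\sinh\beta$, with the same eigenvectors. Hence $0\preceq T_i\preceq\varepsilon^{|A_i|}T$. For any permutation matrix $O$, Hölder's inequality for Schatten norms gives
$$\operatorname{Tr}(T_1\cdots T_nO)\le\prod_i(\operatorname{Tr}T_i^n)^{1/n}\le\varepsilon^{|A|}\operatorname{Tr}T^n.\tag{7}$$
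Taking $O$ to be the identity proves (a).

(b) Apply (7) to the transfer matrix in direction $k+1$, with $O$ given by $S_{k+1}$. By (6), this proves the case $s=n$.

For $s<n$, reflect the cycle of slices $\{x_k=i\}$ in a plane between two slices, at one end of the window containing $A$. Let $A'$ be the image of $A$. Since $T\succeq0$, the measure $\mu_k$ is reflection positive, so
$$\mu_k(A\text{ is broken})^2\le\mu_k(A\cup A'\text{ is broken}).$$
The set $A\cup A'$ has $2|A|$ edges and lies in $2s$ consecutive slices. Downward induction on $s$ finishes the proof. ∎

We will prove, by downward induction on $k=d-1,\dots,1$, that
$$Z_{k+1}\le e^{C\beta n^{k}}Z_k.\tag{$I_k$}$$
The case $k=d-1$ holds because the two models differ only in the signs of $n^{d-1}$ couplings.

## 4. Droplets

In Sections 4 and 5, fix $1\le k\le d-1$ and **assume $(I_k)$**. Write $\mu=\mu_k$, $S=S_k$, and
$$b=\begin{cases}n^{k-1},&k\ge2,\\ \ell,&k=1.\end{cases}$$
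In both cases $n\le e^{\beta b}$.

The *slab* $[i,j]$ is the set of sites of $G_k$ with $i\le x_k\le j$. We work in a slab of between $4\ell$ and $16\ell$ slices. Its edges in directions $1,\dots,\max(k,2)$ are *sheet edges*, and the components they form are *sheets*.

- If $k\ge2$, each sheet is a product of $k-1$ cycles of length $n$ and a path. Translation by $e_{k+1}$ permutes the sheets in a single cycle.
- If $k=1$, there is one sheet. It is the product of a path and a cycle of length $n^{d-1}$.

Apply Lemma 7 to the most frequent direction in a set $A$ of sheet edges. This gives
$$\mu(A\text{ is broken})\le B\,\varepsilon^{|A|/d},\qquad B=\begin{cases}1,&k\ge2,\\e^{C\beta\ell},&k=1.\end{cases}\tag{8}$$

A *box* in a sheet is a product of intervals or arcs. It is *proper* if it misses at least one coordinate value in every direction of the sheet. For a subset $\Delta$ of a sheet, let $\partial\Delta$ be the set of sheet edges with exactly one endpoint in $\Delta$, and put $\|\Delta\|=|\partial\Delta|$.

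A nonempty $\Delta$ is a *droplet* if $\partial\Delta$ is linked and $\Delta$ lies in a proper box with at most $\|\Delta\|+1$ sites per side. Droplets have two elementary properties.

- A droplet has at most $\|\Delta\|$ sites in each slice, since the line in direction $k$ through each such site contains an edge of $\partial\Delta$.
- At most $C^m$ droplets with $\|\Delta\|=m$ contain a given site.

The *contours* of a configuration are the linked components of its set of broken sheet edges. Each contour meets each plaquette of its sheet in an even number of edges. The endpoints of a contour $\gamma$ project, in each direction, onto an interval or arc of at most $|\gamma|+1$ sites. Call the product of these projections the *box of $\gamma$*.

*If the box of $\gamma$ is proper, then $\gamma=\partial\Delta$ for a unique droplet $\Delta$ in that box.* To see this, note that the sheet has dimension at least two. So the complement of the box is connected and contains a full line in every direction. The plaquettes and the closed lines among these generate the cycle space of the sheet. Thus $\gamma$ meets every cycle evenly, and it is the boundary of a set. That set is unique once we require it to avoid the complement of the box.

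Put $q=4e^{-4\kappa}$. Call a random family $\mathcal D$ of droplets *sparse* if, for all distinct $\Delta_1,\dots,\Delta_m$,
$$\mathbb P(\Delta_1,\dots,\Delta_m\in\mathcal D)\le2B^2\prod_iq^{\|\Delta_i\|}.$$
The following two families are sparse. In both, we use only contours whose box is proper.

**(F1)** *The droplets of the contours of two independent samples of $\mu$.* Assign each $\Delta_i$ to one of the samples, in at most $2^m$ ways. Contours of one sample are disjoint, so (8) applies to each sample. Finally, $2\varepsilon^{1/d}\le q$.

**(F2)** *The droplets of the contours of the product $XY$, for any coupling of two samples $X,Y$ of $\mu$.* If an edge set $A$ is broken in $XY$, then at least half of it is broken in one of $X,Y$. By (8),
$$\mathbb P(A\text{ is broken in }XY)\le 2\cdot2^{|A|}B\varepsilon^{|A|/(2d)}\le 2Bq^{|A|}.\tag{9}$$

Two sets *touch* if their distance in $G_k$, using all edges, is at most one. A droplet can touch many droplets in neighbouring sheets, so clusters of droplets may have large volume. The next lemma bounds their cross-sections.

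Fix a slice $\Pi$ of the slab, and let $h(\cdot)$ be the distance to $\Pi$ within the slab. For a deterministic subset $R$ of the slab, put
$$\rho(R)=\sum_{x\in R}e^{-\kappa h(x)}.$$
Let $N(R,\Pi)$ be the number of sites of $\Pi$ that lie in a droplet of $\mathcal D$ joined to $R$ by a chain of successively touching droplets of $\mathcal D$.

**Lemma 8.** *If $\mathcal D$ is sparse, then for $t>0$,*
$$\mathbb P\big(N(R,\Pi)\ge t\big)\le2B^2\exp\big(\rho(R)-\kappa t\big).$$

*Proof.* Take a spanning tree, rooted at $R$, of the touching graph on $R$ and the droplets joined to it. Repeatedly delete leaf droplets that miss $\Pi$. If $N(R,\Pi)\ge t$, the remaining droplets satisfy $\sum\|\Delta\|\ge t$.

Give each droplet the weight $z(\Delta)=(qe^\kappa)^{\|\Delta\|}$, and each tree the product of the weights of its droplets. By a union bound, it suffices to show that the trees rooted at $R$ whose leaves all meet $\Pi$ have total weight at most $e^{\rho(R)}$.

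Let $F_j(\Delta)$ be the total weight of the trees of depth at most $j$, rooted at a droplet $\Delta$, whose leaves all meet $\Pi$. We claim that
$$F_j(\Delta)\le z(\Delta)\,e^{\|\Delta\|-\kappa h(\Delta)}.\tag{10}$$
This is clear for $j=0$. Assume it for $j$. A droplet that touches a site $x$ has $h(\Delta)\ge h(x)-2\|\Delta\|$. Since $qe^{3\kappa}=4e^{-\kappa}$ is small, every set $R'$ satisfies
$$\sum_{\Delta\text{ touching }R'}F_j(\Delta)\le\rho(R')\sum_{m\ge1}(Cqe^{1+3\kappa})^m\le\frac{\rho(R')}3.\tag{11}$$
A droplet has at most $\|\Delta\|$ sites per slice, so $\rho(\Delta)\le3\|\Delta\|e^{-\kappa h(\Delta)}$. A root that misses $\Pi$ must have at least one child. Therefore
$$F_{j+1}(\Delta)\le z(\Delta)\Big(\exp\big(\|\Delta\|e^{-\kappa h(\Delta)}\big)-\mathbf 1_{\{h(\Delta)>0\}}\Big).$$
This gives (10) for $j+1$, because $e^{am}-1\le ae^m$ for $0\le a\le1$.

Finally, summing over the possible sets of children of $R$ and using (11) bounds the total weight by $e^{\rho(R)/3}$. ∎

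Now consider the slab $[0,4\ell]$. Call a contour *short* if it has fewer than $\ell$ edges, and *long* otherwise. Short contours have proper boxes. Flipping the droplets of all short contours of $\sigma$, one after another, produces a configuration $\bar\sigma$ on the slab, which we call the *skeleton* of $\sigma$.

The broken sheet edges of $\bar\sigma$ are exactly the edges of the long contours. Moreover, $\bar\sigma=\sigma$ outside the flipped droplets, and $\overline{S\sigma}=S\bar\sigma$.

**Lemma 9.** *There is a set $\mathcal T$ of skeletons such that*
$$|\mathcal T|\le e^{C\beta b},\qquad \mu(\bar\sigma\notin\mathcal T)\le n^{-2d},$$
*and, for every $s\in\mathcal T$, the set $\{s\ne Ss\}$ has at most $Cb$ sites in each slice.*

*Proof.* Let $\lambda$ be the total number of edges in long contours. If $\lambda=m$, there are at most $m/\ell$ long contours. By (1), their union has at most $C^m(dn^d)^{m/\ell}\le(Ce^\kappa)^m$ possible values. Since $\varepsilon^{1/d}\le 2e^{-8\kappa}$, (8) gives
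$$\mu(\lambda\ge m)\le2Be^{-2\kappa m}.\tag{12}$$

*Case $k=1$.* Let $\mathcal T$ consist of the skeletons with $\lambda\le C'\ell$. By (12), a large constant $C'$ gives the probability bound. There is only one sheet, so a skeleton is determined up to sign by its long contours. This gives the bound on $|\mathcal T|$. Finally, $s(x)\ne Ss(x)$ exactly when the sheet edge $\{x,x+e_2\}$ is broken in $s$, and there are at most $C'\ell$ such edges.

*Case $k\ge2$.* Here $B=1$. By (12), with probability at least $1-2n^{-4d}$ there is no long contour. Then $s=\bar\sigma$ is constant along each sheet, and $\{s\ne Ss\}$ is a union of sheets. Call these sheets *marked*. They determine $s$ up to sign.

Let $\Pi$ be slice $0$. Each sheet has $b$ sites in $\Pi$. Apply Lemma 8 and (F1), with $R$ equal to these $b$ sites. The probability that droplets cover at least $b/4$ of them is at most $2e^{b-\kappa b/4}\le2e^{-b}$.

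Suppose that this happens in no sheet, and that at least $m$ sheets are marked. Choose $m$ of them, and consider the $mb$ edges $\{x,x+e_{k+1}\}$ with $x\in\Pi$ in a chosen sheet. At least half of these edges have both endpoints uncovered, and so are broken in $\sigma$. By Lemma 7(b) for a single slice and $(I_k)$, this has probability at most
$$n^{dm}\,2^{mb}\,e^{C\beta b}\,\varepsilon^{mb/2}.$$
Since $b\ge n$, this is at most $e^{-b}$ when $m$ is a large enough constant.

Let $\mathcal T$ consist of the skeletons with no long contour and fewer than $m$ marked sheets. Then $|\mathcal T|\le n^C$, and the failure probability is at most $2n^{-4d}+(2n^d+1)e^{-n}\le n^{-2d}$. ∎

## 5. The cost of a shear

Write $\sigma_{[i]}$ for the restriction of $\sigma$ to slice $i$. Put $H=T^{2\ell}$ and $M=H^2$. For slice configurations $x,x'$, define
$$r(x,x')=\frac{M(Sx,x')}{M(x,x')}.$$
This is the factor by which the partition function of the slab $[0,4\ell]$ changes when one face is shifted by one unit.

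The pair $(\sigma_{[0]},\sigma_{[4\ell]})$ has the symmetric law $M(x,x')T^{n-4\ell}(x',x)/Z_k$. So by (6),
$$\mu\big(r(\sigma_{[0]},\sigma_{[4\ell]})\big)=\mu\big(r(\sigma_{[4\ell]},\sigma_{[0]})\big)=\frac{Z_{k-1}}{Z_k}\le1.\tag{13}$$

**Proposition 10.** *Assume $(I_k)$. There is $C$ such that, with $\theta=e^{-C\beta b}$,*
$$\mu\big(r(\sigma_{[0]},\sigma_{[4\ell]})<\theta\big)\le2n^{-2d}.$$

*Proof.* We use two exchanges to shear two independent samples in opposite directions. The parameter $K$ below is chosen in Step 3.

*Step 1: one exchange.* Consider a pair of configurations on $[0,2\ell]$, with disagreement set $D$. Let $Q$ be the set of sites joined to slice $0$ by a path in $D\cap[0,\ell]$. Call the pair *separable* if $Q$ has at most $K$ sites in slice $\ell$.

Every edge from $Q$ to $D\setminus Q$ leads from slice $\ell$ to slice $\ell+1$. So a separable pair has $e(Q)\le K$. Exchange on $Q$ swaps the two left faces and leaves the right faces unchanged. It is injective, because it preserves $D$ and hence $Q$.

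Apply (3) with the weight $w(\omega)=\prod_iT(\omega_{[i-1]},\omega_{[i]})$. The separable pairs with faces $(a,a')$ and $(c,c')$ have total weight at most
$$e^{4\beta K}H(c,a')H(a,c').\tag{14}$$
The same definition and bound apply, after translation, on $[2\ell,4\ell]$.

*Step 2: two exchanges.* Let $X,Y$ be independent with law $\mu$. Let $\mathcal A$ be the event that $(SX,Y)$ is separable on $[0,2\ell]$ and $(X,Y)$ is separable on $[2\ell,4\ell]$.

Condition on the faces $(x,x')$ of $X$ and $(y,y')$ of $Y$ in slices $0$ and $4\ell$. Sum over $u=X_{[2\ell]}$ and $v=Y_{[2\ell]}$. The weights are $S$-invariant, so (14) gives
$$\begin{aligned}\mathbb P(\mathcal A\mid x,x',y,y')&\le\frac{e^{8\beta K}\sum_{u,v}H(y,Su)H(Sx,v)\,H(v,x')H(u,y')}{M(x,x')M(y,y')}\\&=e^{8\beta K}\,\frac{M(Sx,x')M(y,Sy')}{M(x,x')M(y,y')}\\&=e^{8\beta K}\,r(x,x')\,r(y',y).\end{aligned}$$
Let $E=\{r(X_{[0]},X_{[4\ell]})<\theta\}$. Averaging over $Y$ with (13), we obtain
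$$\mathbb P(\mathcal A\cap E)\le\theta e^{8\beta K}.\tag{15}$$

*Step 3: samples with the same skeleton are separable.* Fix $s\in\mathcal T$. Let $\Pi$ be slice $\ell$, and let $R$ be the union of slice $0$ and $\{s\ne Ss\}$. By Lemma 9 and (1),
$$|R\cap\Pi|\le Cb,\qquad\rho(R)\le n^de^{-\kappa\ell}+Cb\le Cb.$$

If $\bar X=\bar Y=s$, then every disagreement of $SX$ and $Y$ lies in $R$ or in a droplet of $SX$ or $Y$. Follow a path in the disagreement set from its last visit to $R$. This shows that $|Q\cap\Pi|\le|R\cap\Pi|+N(R,\Pi)$, where $N$ refers to the droplets of $SX$ and $Y$. That family is sparse by (F1).

The same argument applies to $(X,Y)$ on the right half, with $\Pi$ equal to slice $3\ell$ and $R$ equal to slice $2\ell$. Lemma 8, applied under the unconditioned law, gives
$$\mathbb P(\bar X=\bar Y=s,\ \mathcal A^c)\le4B^2\exp\big(Cb-\kappa(K-Cb)\big).\tag{16}$$

Recall that $B$, $n$ and $|\mathcal T|$ are all at most $e^{C\beta b}$. Choose $K=C'b$ so that the right side of (16) is at most $\frac12(n^{2d}|\mathcal T|)^{-2}$. Then choose $\theta=e^{-C''\beta b}$ so that the right side of (15) obeys the same bound.

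*Step 4: conclusion.* By independence, for each $s\in\mathcal T$,
$$\mathbb P(E,\ \bar X=s)^2\le\mathbb P(E,\ \bar X=\bar Y=s)\le(n^{2d}|\mathcal T|)^{-2}.$$
Take square roots, sum over $s\in\mathcal T$, and add $\mu(\bar\sigma\notin\mathcal T)\le n^{-2d}$. ∎

**Closing the induction.** If $k\ge2$, then (13) and Proposition 10 give
$$\frac{Z_{k-1}}{Z_k}\ge\frac\theta2\ge e^{-C\beta n^{k-1}},$$
which is $(I_{k-1})$. Hence $(I_k)$ holds for all $1\le k\le d-1$, and the results of Sections 4 and 5 are unconditional.

## 6. The helical torus forgets its sign in polynomial time

From now on $k=1$, $\mu=\mu_1$ and $S=S_1$. By (1), $B\le n^C$ and $\theta\ge n^{-C}$. For a slab $\Sigma$, let $\mathsf E_\Sigma$ denote conditional expectation given the spins outside $\Sigma$.

**Lemma 11.** *For each constant $a=a(d)$ there is $C$ such that, for every slab $\Sigma$ of fewer than $8\ell$ slices and every $|f|\le1$,*
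$$\mu|f-\mathsf E_\Sigma f|\le n^C\|\nabla f\|_\mu+n^{-a}.$$

*Proof.* We may assume $\Sigma\subset[1,8\ell-1]$. Let $X$ have law $\mu$, and obtain $Y$ by resampling $\Sigma$. Both have law $\mu$, and they are conditionally independent given the spins outside $\Sigma$.

Work in the slab $[-1,8\ell+1]$. By (9), the probability that $XY$ has a contour with at least $n/2$ edges is at most $n^C(Cq)^{n/2}\le n^{-a}/4$.

Suppose there is no such contour. All contours lie in $[0,8\ell]$, so their boxes are proper and they bound droplets. Flipping these droplets turns $XY$ into a constant function on the sheet. The constant is $1$, as one sees on slice $-1$. Thus the droplets cover $D=\{X\ne Y\}$.

It follows that the component of $D$ containing a site $v$ has at most $N(\{v\},\Pi)$ sites in any slice $\Pi$. Use (F2), Lemma 8, and a union bound over $v$ and $\Pi$:
$$\mathbb P(D\text{ is not }m\text{-thin})\le\frac{n^{-a}}4+2n^{d+1}B^2e^{1-\kappa m}.$$
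For $m=C\ell$ with $C$ large, this is at most $n^{-a}/2$. Apply Lemma 5 conditionally on the spins outside $\Sigma$, and average. ∎

**Proposition 12.** *For $f:\Omega_1\to[-1,1]$,*
$$\mu\big|f(-\sigma)-f(\sigma)\big|\le n^C\|\nabla f\|_\mu+2n^{-d}.$$

*Proof.* On $\Omega_1$, the relations (5) say that $S_j^n=S_{j+1}$ for $1\le j<d$. Hence $S^{n^{d-1}}\sigma=-\sigma$. Since $\mu$ is $S$-invariant, it suffices to prove
$$\mu|f\circ S-f|\le n^C\|\nabla f\|_\mu+2n^{1-2d}.\tag{17}$$

Let $p=n/(4\ell)$, let $x_j=\sigma_{[4\ell j]}$ for $j\in\mathbb Z/p\mathbb Z$, and let $x=(x_0,\dots,x_{p-1})$. The law of $x$ is
$$\hat\mu(x)=Z_1^{-1}\prod_jM(x_j,x_{j+1}).$$
Put
$$g=\mu(f\mid x),\qquad g_j=\mu(f\mid x_i,\ i\ne j).$$
Let $\eta$ denote the right side of Lemma 11, with $a$ to be chosen.

By the Markov property, $g$ is obtained from $f$ by applying $\mathsf E_\Sigma$ for each of the $p$ slabs strictly between consecutive selected slices. These operators are $L^1$ contractions. Also $g-g_j=\mu(f-\mathsf E_{\Sigma_j}f\mid x)$, where $\Sigma_j$ is the slab strictly between slices $4\ell(j-1)$ and $4\ell(j+1)$. Therefore
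$$\mu|f-g|\le p\eta,\qquad\hat\mu|g-g_j|\le\eta.\tag{18}$$

Now shift the selected slices one at a time:
$$x^{(j)}=(Sx_0,\dots,Sx_{j-1},x_j,\dots,x_{p-1}),\qquad0\le j\le p.$$
The ratio $\hat\mu(x^{(j)})/\hat\mu(x)$ equals $1$ for $j=0$ and $j=p$. For $0<j<p$ it equals
$$r(x_{j-1},x_j)\,r(x_0,x_{p-1}).$$
Let $\mathcal G$ be the event that all $p$ values of $r$ appearing in these ratios are at least $\theta$. By Proposition 10, translation invariance and the symmetry of the law of two faces, $\hat\mu(\mathcal G^c)\le2pn^{-2d}$.

On $\mathcal G$ we have $\hat\mu(x)\le\theta^{-2}\hat\mu(x^{(j)})$ for every $j$. Each map $x\mapsto x^{(j)}$ is a bijection, and $g_j(x^{(j)})=g_j(x^{(j+1)})$. Hence
$$\sum_{x\in\mathcal G}\hat\mu(x)\,\big|g(x^{(j+1)})-g(x^{(j)})\big|\le2\theta^{-2}\,\hat\mu|g-g_j|\le2\theta^{-2}\eta.$$
Sum over $j$ and use (18):
$$\mu|f\circ S-f|\le2p(1+\theta^{-2})\eta+4pn^{-2d}.$$
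Since $\theta\ge n^{-C}$ and $4p\le n$, a large enough $a$ gives (17). ∎

## 7. Proof of Theorem 1

Fix $\Lambda\subset\Lambda_L$. Let $\pi=\mu_\Lambda^+$, and let $P_t$ be its semigroup. Put $\delta=1/40$, and let $n$ be the smallest power of $2$ with $n\ge e^\beta L^d$. Define
$$\Lambda'=\{1-L,\dots,2L\}^d,\qquad\Lambda''=\{-L,\dots,2L+1\}^d,\qquad\nu^\pm=\mu_{\Lambda'}^\pm.$$
Then $|\Lambda'|\le n$. The box $\Lambda''$ embeds in $G_1$, and on it the interaction of $\mu$ is the usual ferromagnetic one.

### 7.1. Comparing the helical torus with the pure phases

**Lemma 13.** *Let $g$ be a function of the spins in $\Lambda_L$, with values in $[0,1]$. Then*
$$\mu(g)\ge\tfrac12\nu^+(g)-\delta.$$
*If also $g(-\sigma)=g(\sigma)$, then $\mu(g)\le2\nu^-(g)+\delta$.*

*Proof.* Let $X\sim\mu$ and $Y\sim\nu^+$ be independent. Let $A_\pm$ be the event that no path in $\{\pm X\ne Y\}\cap\Lambda''$ joins $\Lambda_L$ to $\Lambda''\setminus\Lambda'$. We first show that
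$$\mathbb P(A_+\cup A_-)\ge1-\delta.\tag{19}$$

If both events fail, there are two crossing paths, one with $XY=-1$ and one with $XY=1$. Remove from $\Lambda''$ the component of $\{XY=-1\}$ that contains the first path. Let $V$ be the component of the remainder that contains the second. Both $V$ and $\Lambda''\setminus V$ are connected, so the edges between them form a linked set. These edges are broken in $XY$. There is one in each of the $L$ connected shells $\{\operatorname{dist}_\infty(\cdot,\Lambda_L)=i\}$, $1\le i\le L$.

Thus $\Lambda''$ is *bad*, meaning that it contains a linked set of $L$ edges, each broken in $X$ or in $Y$.

Place $m\ge(n/(10L))^d$ disjoint translates of $\Lambda''$ in $\{0,\dots,n-1\}^d$. Give each its own independent translated copy of $Y$, and let $J$ be the number of bad translates. By translation invariance, $\mathbb EJ=m\,\mathbb P(\Lambda''\text{ is bad})$.

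Suppose for a moment that $X$ has instead the free-boundary Ising law on $\{0,\dots,n-1\}^d$. By (2), any $j$ specified translates are then all bad with probability at most $\alpha^j$, where
$$\alpha=d(3L+2)^d(C\varepsilon)^L.$$
So under that law $\mathbb Ee^J\le(1+2\alpha)^m$.

The measure $\mu$ has $dn^{d-1}$ additional edges, so its density with respect to the free-boundary law is at most $e^{2d\beta n^{d-1}}$. By Jensen's inequality, under $\mu$ we get $\mathbb EJ\le2d\beta n^{d-1}+2m\alpha$. Therefore
$$\mathbb P(\Lambda''\text{ is bad})\le2d\beta\,10^de^{-\beta}+2\alpha.$$
For large $\beta$ this is at most $\delta$, uniformly in $L$. This proves (19).

On $A_+$, exchange $X$ and $Y$ on those components of $\{X\ne Y\}\cap\Lambda''$ that meet $\Lambda_L$. This is a weight-preserving involution of $A_+$. Also $(-X,Y)$ has the same law as $(X,Y)$. Hence
$$\mathbb E[g(X);A_+]=\mathbb E[g(Y);A_+]=\mathbb E[g(Y);A_-].$$
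With (19), this gives the first claim. If $g$ is even, then $\mathbb E[g(X);A_-]$ has the same value. So $\mu(g)\le2\nu^+(g)+\delta=2\nu^-(g)+\delta$. ∎

### 7.2. Moving within a phase and between phases

Let $\mathcal F$ be the set of increasing functions $\{\pm1\}^\Lambda\to[0,1]$. It is preserved by $P_t$. All comparisons below use the standard monotone coupling, with common clocks and common uniform variables.

**Lemma 14.** *There are times $t_1,t_2,t_3,t_4\le n^C$ such that, for every $F\in\mathcal F$:*

1. $P_{t_1}F(-)\ge\nu^-(F)-\delta$;
2. $\nu^-(P_{t_2}F)\ge\frac14\nu^+(F)-2\delta$;
3. $\nu^+(P_{t_3}F)\ge\pi(F)-\delta$;
4. $P_{t_4}F(+)\le\pi(F)+\delta$.

*Proof.* We begin with (2). Let $\tilde P_t$ be the heat-bath semigroup of $\mu$. Inside $\Lambda$ this dynamics uses the ordinary update rule, and the spins surrounding $\Lambda$ are at most $+1$. Thus $P_tF(\sigma|_\Lambda)\ge\tilde P_tF(\sigma)$ for every $\sigma\in\Omega_1$.

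By Proposition 12 and the gradient bound (4) of Section 2, there is $t_2\le n^C$, independent of $F$, such that
$$\mu\big|\tilde P_{t_2}F(\sigma)-\tilde P_{t_2}F(-\sigma)\big|\le\delta.$$
The function $g(\sigma)=\min\{P_{t_2}F(\sigma),P_{t_2}F(-\sigma)\}$ is even and depends only on the spins in $\Lambda$. It satisfies
$$\mu(g)\ge\mu(\tilde P_{t_2}F)-\delta=\mu(F)-\delta.$$
Both parts of Lemma 13 now give
$$\nu^-(P_{t_2}F)\ge\nu^-(g)\ge\tfrac12\big(\mu(F)-2\delta\big)\ge\tfrac14\nu^+(F)-2\delta.$$

For the other three statements, we change the domain one site at a time. Suppose $U,U'\subset\Lambda'$ differ by one site. The marginal of $\mu_U^\pm$ on $U'$ has density at most $e^{8d\beta}\le n^{8d}$ with respect to $\mu_{U'}^\pm$. So Lemma 6 gives a time $t\le n^C$ with
$$\big|\mu_U^\pm(P_t^{U',\pm}F)-\mu_{U'}^\pm(F)\big|\le n^{-2d}.\tag{20}$$
Here the dynamics $P_t^{U',\pm}$ keeps every spin outside $U'$ equal to $\pm1$. The monotone coupling gives three comparisons:

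- $P_tF\ge P_t^{U',-}F$ for every $U'$;
- $P_tF\ge P_t^{U',+}F$ if $U'\supset\Lambda$;
- $P_tF\le P_t^{U',+}F$ if $U'\subset\Lambda$.

For statement 1, grow $U$ from $\emptyset$ to $\Lambda'$ with minus boundary. At each step, (20) and the first comparison give $\mu_U^-(P_tF)\ge\mu_{U'}^-(F)-n^{-2d}$ for all $F\in\mathcal F$. Since $P_t$ preserves $\mathcal F$, these inequalities can be chained.

For statement 3, shrink $U$ from $\Lambda'$ to $\Lambda$ with plus boundary and use the second comparison. For statement 4, grow $U$ from $\emptyset$ to $\Lambda$ with plus boundary and use the third. Each chain has at most $n$ steps, so its total error is at most $n^{1-2d}\le\delta$. ∎

### 7.3. Contraction

Let $t_*=t_1+t_2+t_3+t_4$. Lemma 14 and the invariance of $\pi$ give, for $F\in\mathcal F$,
$$P_{t_*}F(-)\ge\tfrac14\pi(F)-4\delta,\qquad P_{t_*}F(+)\le\pi(F)+\delta.$$
Hence $P_{t_*}F(+)-P_{t_*}F(-)\le\frac34+5\delta=\frac78$. By rescaling, $P_{t_*}$ contracts the oscillation of every increasing function by the factor $7/8$.

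Apply this repeatedly to the indicators of $\{\sigma_v=1\}$. In the monotone coupling, the chains started from all plus and all minus differ at time $jt_*$ with probability at most $L^d(7/8)^j$. All other chains lie between these two. Therefore
$$t_{\rm mix}\le Ct_*\log L\le(e^\beta L)^C.\tag{21}$$

### 7.4. Removing the dependence on $\beta$

If $e^{4\beta}\le256L^{2d+1}$, then (21) already proves the theorem. Otherwise we compare with the zero-temperature dynamics, in which an updated spin follows the majority of its neighbours and ties are broken fairly.

Consider that dynamics in $\Lambda_L$, and order the lines in direction $1$ lexicographically. Suppose all lines before the current one are plus. Each of their sites has at least $d+1$ plus neighbours, so they stay plus forever.

In the current line, let $i<L$ be the length of the initial run of plus spins. Sites before $i$ have at least $d+1$ plus neighbours. Sites $i$ and $i+1$ have at least $d$. So $i$ increases at rate at least $1/2$, and decreases, by one, at rate at most $1/2$. By comparison with a reflected simple random walk, it reaches $L$ in expected time at most $L(L+1)$.

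The all-plus state is therefore reached in expected time at most $2L^{d+1}$. By Markov's inequality, it is reached by time $16L^{d+1}$ with probability at least $7/8$. By monotonicity the same holds in $\Lambda$.

An update at inverse temperature $\beta$ agrees with the zero-temperature update unless its uniform variable lies within $e^{-4\beta}$ of $0$ or $1$. The probability of any such update before time $16L^{d+1}$ is at most $32L^{2d+1}e^{-4\beta}\le1/8$. So all initial states have coalesced by that time with probability at least $3/4$, and $t_{\rm mix}\le16L^{d+1}$. This completes the proof of Theorem 1. ∎

## 8. Proofs of the corollaries

Corollary 4 was deduced in the introduction.

*Proof of Corollary 2.* For a reversible continuous-time chain, the Poincaré constant is at most $t_{\rm mix}/\log2$. By [4, Corollary A.4], the log-Sobolev constant is at most a universal constant times $\log(1/\min_\sigma\pi(\sigma))$ times the Poincaré constant. Here the logarithm is at most $C\beta L^d$. ∎

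*Proof of Corollary 3.* Couple the process started from all plus monotonically with a stationary process of law $\mu^+$. Let $\psi(t)$ be the probability that they differ at the origin at time $t$. By translation invariance,
$$\mu^+\big|P_tf(+)-P_tf\big|\le2m\psi(t).$$
Both terms in the corollary are therefore at most $4m\psi(t)$.

Let $U=\{-R,\dots,R\}^d$. By monotonicity, Theorem 1 and submultiplicativity of the distance to equilibrium,
$$\psi(t)\le2^{-\lfloor t/(2R+1)^C\rfloor}+\mu_U^+(\sigma_0=1)-\mu^+(\sigma_0=1).$$

To bound the last difference, take independent samples of $\mu_U^+$ and $\mu_{U'}^+$, where $U'\supset U$. If the disagreement component of the origin stays inside $U$, exchanging the samples on it preserves their joint weight. Otherwise its outer boundary is a linked set of $j\ge R$ edges, within distance $Cj$ of the origin, each broken in one of the samples. By (2), this has probability at most $\sum_{j\ge R}Cj^d(C\varepsilon)^j\le Ce^{-R}$.

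Letting $U'\uparrow\mathbb Z^d$ bounds the difference by $Ce^{-R}$. Taking $R$ to be a sufficiently small power of $t$ gives $\psi(t)\le Ce^{-t^c}$. ∎
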